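# Eigenfunctions and Plancherel theorem for the hyperbolic Ruijsenaars–van Diejen systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the joint eigenfunctions of the hyperbolic relativistic Calogero–Moser system of type $BC_n$, for every $n$ and all five couplings, and of the analogous system for every reduced root system. We prove meromorphy with an explicit polar factor, bispectral and modular duality, and factorized asymptotics. We prove that the eigenfunction transform is unitary on an explicit open polytope of couplings. The periods may be arbitrary positive numbers, so the physical case $|q|=1$ is covered, including roots of unity.

## 1. Introduction

Belousov, Derkachov and Khoroshkin [BDK1, BDK2] construct the eigenfunctions of the $BC_n$ Toda chain, prove their dual difference equations, and give heuristic proofs of orthogonality and completeness. That chain is a multiple degeneration of van Diejen's hyperbolic relativistic Calogero–Moser system [vD1, vD2]. The Hamiltonians of this parent system are the Koornwinder difference operators with $|q|=1$, acting on functions on $\mathbb R^n$. We diagonalize the parent system.

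**Previous results.**

- Rank one was solved by Ruijsenaars [R]. Groenevelt and Ledoux [GL] extend its unitarity range and construct nested multivariate functions. As they point out, these are not the Weyl-invariant many-body eigenfunctions.
- In type $A$, Hallnäs and Ruijsenaars [HR] constructed eigenfunctions as iterated integrals and found their asymptotics. Duality and unitarity were proved by Belousov, Derkachov, Kharchev and Khoroshkin [BDKK], and extended in [BK].
- For general root systems there are Harish-Chandra series for $|q|<1$, due to Letzter, van Meer and Stokman (see [St]). There are also elementary eigenfunctions at a discrete set of couplings [C, Bi].

To my knowledge, no eigenfunction transform at $|q|=1$ and general couplings was known in rank at least two outside type $A$. The theorem in §2 provides it for $BC_n$ and all reduced types, including the exceptional ones.

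**Method.** For non-real periods we symmetrize the product of a Harish-Chandra series and its modular partner. This follows the pattern of Heckman–Opdam theory and of holomorphic-block factorization [BDP], which is a theorem in rank one [BRS]. The main difficulty is the continuation to real periods, where the series have small denominators. Such continuations (compare [GW]) are usually read off from an integral representation. We instead combine the Levinson–Sjöberg theorem with a rigidity argument at free couplings (§7).

We do not treat couplings outside the polytope in the Hilbert space theory, nor the passage to the Toda limit.

## 2. The theorem

### 2.1 The double sine function

Scale the periods to $b^{\pm1}$ with $\operatorname{Re}b>0$. Put $Q=b+b^{-1}$ and $\Lambda=\mathbb Zb+\mathbb Zb^{-1}$. Let $E(z)$ be the reciprocal of the Barnes double gamma function. It is holomorphic in $(z,b)$ and has one zero $-mb-k/b$ for each pair of integers $m,k\ge0$. The double sine $S(z)=E(Q-z)/E(z)$ satisfies

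$$S(z+b^{\pm1})=2\sin(\pi b^{\pm1}z)S(z),\qquad \frac1{S(z)S(-z)}=-4\sin(\pi bz)\sin(\pi z/b).\tag{2.1}$$

Put $\vartheta(z)=z(z-Q)+(Q^2+1)/6$. As $\operatorname{Im}z\to\pm\infty$, locally uniformly in $\operatorname{Re}z$ and $b$,

$$S(z)=e^{\mp\pi i\vartheta(z)/2}\bigl(1+O(e^{-\theta|z|})\bigr),\qquad\theta>0.\tag{2.2}$$

For non-real $b$, the last factor is a convergent power series in $e^{\pm2\pi ibz}$ times one in $e^{\pm2\pi iz/b}$. Both have constant term 1.

### 2.2 Root data

Let $V=\mathbb R^n$, with inner product extended bilinearly to $V_{\mathbb C}$. The data are a root system $R$ and a lattice $L$, together with a vector $\alpha'$ and a list of couplings $G_\alpha$ for each root. A hat denotes the corresponding object for the dual data.

**Reduced case.** $R$ is irreducible and reduced, and $\hat R=R^\vee$. The lattices $L$ and $\hat L$ are the coweight and weight lattices. We put $\alpha'=\alpha$ and $G_\alpha=\hat G_{\alpha^\vee}=(g_\alpha)$, with $g_\alpha$ Weyl invariant.

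**Case $BC_n$.** Here $R=\hat R=\{\pm e_j\pm e_k,\pm2e_j\}$ and $L=\hat L=\mathbb Z^n$. For short roots, $\alpha'=\alpha$, $G_\alpha=\hat G_\alpha=(g)$ and $g_\alpha=g$. For long roots, $\alpha'=\alpha/2$, $G_\alpha=(\gamma_0,\dots,\gamma_3)$, $\hat G_\alpha=(\hat\gamma_0,\dots,\hat\gamma_3)$ and $g_\alpha=\hat\gamma_0$, where

$$\hat\gamma_0=\tfrac12(\gamma_0+\gamma_1+\gamma_2+\gamma_3-Q),\qquad \hat\gamma_r=\gamma_0+\gamma_r-\hat\gamma_0\quad(r=1,2,3).$$

Write $\mathbf g$ for the vector of couplings. The *parameters* are $(b,\mathbf g)$.

Let $W$ be the Weyl group, $w_0$ its longest element, and $V_+$ the open positive chamber. For the simple roots, the $\alpha_i'$ form a basis of the dual lattice $L^*$. Let $L^*_+$ be their nonnegative integer span, $\varpi_i\in L$ the dual basis, and $\lambda_0=\sum\varpi_i$. If $\hat\alpha\in\hat R$ is positively proportional to $\alpha$, then $s_\alpha y=y-(\hat\alpha\cdot y)\alpha'$. Define

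$$\rho=\frac12\sum_{\alpha>0}g_\alpha\alpha,\qquad c_\alpha(x)=\frac{S(\alpha\cdot x)}{\prod_{\gamma\in G_\alpha}S(\alpha'\cdot x+\gamma)},\qquad c=\prod_{\alpha>0}c_\alpha,$$

$$\Delta(x)=\frac1{c(x)c(-x)},\qquad \mathcal E(x)=\prod_{\alpha\in R}\prod_{\gamma\in G_\alpha}E(Q-\gamma-\alpha'\cdot x).$$

The physical region is $x\in iV$, with Lebesgue measure $dx=d(\operatorname{Im}x)$.

### 2.3 Operators and statement

Put $q=e^{-2\pi ib^2}$, $X^\mu=e^{-2\pi ib\,\mu\cdot x}$ and $Y^\nu=e^{-2\pi ib\,\nu\cdot y}$. To each $p(y)=\sum p_\nu Y^\nu\in\mathbb C[L]^W$ belongs a Macdonald–Koornwinder operator

$$D_pf(x)=\sum_{\nu\in L}A^p_\nu(x)f(x+b\nu),$$

whose properties are recalled in §3. For $BC_n$ and $p=\sum_j2\cos2\pi by_j$ it is

$$D_pf=\sum_{j,\pm}A_j(\pm x)\bigl(f(x\pm be_j)-f(x)\bigr)+p(\rho)f,$$

$$A_j(x)=\frac{4\prod_r\sin\pi b(x_j+\gamma_r)}{\sin(2\pi bx_j)\sin\pi b(2x_j+b)}\prod_{k\ne j,\ \pm}\frac{\sin\pi b(x_j\pm x_k+g)}{\sin\pi b(x_j\pm x_k)}.$$

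**Theorem.** There is a meromorphic function $\Phi(x,y)=\Phi(x,y;b,\mathbf g)$ with the following properties.

1. **Holomorphy.** $\mathcal E(x)\hat{\mathcal E}(y)\Phi(x,y)$ is jointly holomorphic for all $x,y\in V_{\mathbb C}$, all complex $\mathbf g$, and $\operatorname{Re}b>0$.

2. **Symmetries.** $\Phi$ is $W$-invariant in each variable and invariant under $b\mapsto b^{-1}$. Moreover, $\Phi(x,y)=\hat\Phi(y,x)=\Phi(-x,-y)$.

3. **Equations.** For all $p\in\mathbb C[L]^W$ and $\hat p\in\mathbb C[\hat L]^W$,
$$D_p\Phi(\cdot,y)=p(y)\Phi(\cdot,y),\qquad \hat D_{\hat p}\Phi(x,\cdot)=\hat p(x)\Phi(x,\cdot).$$
The same equations hold with $b$ replaced by $b^{-1}$.

4. **Asymptotics.** Put
$$\Phi^{\rm as}(x,y)=\sum_{w\in W}\hat c(wy)e^{2\pi i(\rho-wy)\cdot x}.$$
For $v\in V_+$ and generic $y\in iV$, the function $e^{-2\pi i\rho\cdot x}(\Phi-\Phi^{\rm as})$ decays exponentially along $x=itv$, $t\to\infty$. For real parameters this holds for every regular $y\in iV$.

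5. **Plancherel theorem.** Let $b>0$ or $|b|=1$, and let all couplings and dual couplings lie in $(0,Q)$. Then
$$\mathcal Ff(y)=\int_{iV_+}f(x)\Phi(-x,y)\Delta(x)\,dx$$
extends to a unitary map from $L^2(iV_+,\Delta)$ onto $L^2(iV_+,\hat\Delta)$. Its inverse is
$$\mathcal G\phi(x)=\int_{iV_+}\phi(y)\Phi(x,y)\hat\Delta(y)\,dy.$$

In the setting of part 5 with $b>0$, the operators $\mathcal F^{-1}p\mathcal F$ with real $p_\nu$, and their modular partners, are therefore strongly commuting self-adjoint operators. Their joint spectrum is simple and purely absolutely continuous. On the core $\mathcal G\,C_c(iV_+)$ they act by the difference expressions $D_p$.

**Conventions.** A *tube* is a set $\{|\operatorname{Re}x|\le r\}$. In estimates the parameters range over a compact set. The positive constants $C,N,\theta$ may depend on that set and on the tubes. The constants $C,N$, but not $\theta$, may also depend on an arbitrary number $\epsilon\in(0,1]$.

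## 3. Known facts and two lemmas

We use the following facts about the operators with multiplicative parameters $q$ and $e^{-2\pi ib\gamma}$, $\gamma\in G_\alpha$. See [M, Chs. 4–5, cases (1.4.1) and (1.4.3)] and [vD1]. For the simplicity of the poles in (M2) see also [GKV].

**(M1)** The map $p\mapsto D_p$ is an algebra homomorphism into the $W$-invariant difference operators. For an orbit sum $p=m_\lambda$, only shifts $\nu\in(\lambda+\hat L^*)\cap\operatorname{conv}(W\lambda)$ occur. The extreme coefficients are

$$A^p_\nu(x)=\prod_{\alpha\cdot\nu>0}\frac{c_\alpha(x)}{c_\alpha(x+b\nu)},\qquad\nu\in W\lambda.\tag{3.1}$$

**(M2)** Each $A^p_\nu$ is a polynomial in the $X^{-\alpha_i'}$, holomorphic in the parameters, divided by a product of factors $1-q^kX^{-\alpha}$ with distinct pairs $(k,\alpha)$, $\alpha>0$. Its constant term is $p_\nu e^{-2\pi ib\rho\cdot\nu}$. It is constant in $x$ at the free point. There the four long-root parameters of $BC_n$ are $\pm1,\pm q^{1/2}$, and all other multiplicative couplings are 1.

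**(M3)** With $p^*(y)=p(-y)$,

$$\Delta(x)A^p_\nu(x)=(\Delta A^{p^*}_{-\nu})(x+b\nu).$$

This is the usual formal symmetry. By (2.1), $\Delta$ has the same shift ratios as the Macdonald–Koornwinder weight.

**(M4)** $D_p$ preserves the space $\mathbb C[\hat L]^W$ of invariant Laurent polynomials in $X$. For generic parameters, the monic Macdonald–Koornwinder polynomials satisfy $D_pP_\lambda=p(\rho+b\lambda)P_\lambda$ and $P_\lambda(-x)=P_{-w_0\lambda}(x)$. Their coefficients are rational over $\mathbb Q$ and unchanged when all multiplicative parameters are inverted. The evaluation and symmetry theorems [Ch, Sa] give the Pieri rule: if $P^\circ_\lambda=\hat c(\rho+b\lambda)P_\lambda$, then for $\lambda$ far from the walls

$$\hat p\,P^\circ_\lambda=\sum_\mu\hat A^{\hat p}_\mu(\rho+b\lambda)P^\circ_{\lambda+\mu}.$$

We also need the asymptotics of $c$. Put $\ell(x)=\min_i\alpha_i'\cdot\operatorname{Im}x$. By (2.2), as $\ell(x)\to\infty$ in a tube,

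$$c(wx)=\chi(w)e^{2\pi i\rho\cdot x}\bigl(1+O(e^{-\theta\ell(x)})\bigr),\tag{3.2}$$

where

$$\chi(w)=\prod_{\alpha>0}\exp\Bigl(\frac{\pi i}2\operatorname{sgn}(w^{-1}\alpha)\Bigl[\sum_{\gamma\in G_\alpha}\vartheta(\gamma)-\vartheta(0)\Bigr]\Bigr).$$

The elements $w$ and $w^{-1}$ have equally many inversions in each root orbit. The map $(\gamma_r-Q/2)\mapsto(\hat\gamma_r-Q/2)$ is orthogonal. Hence

$$\chi(w)=\chi(w^{-1})=\hat\chi(w).\tag{3.3}$$

**Lemma 1.** Suppose the characters $\nu\mapsto e^{-2\pi ib\nu\cdot wy}$ of $L$ are distinct. Then the ideal of $\mathbb C[L]$ generated by the $m_{\varpi_i}-m_{\varpi_i}(y)$ is the intersection of their $|W|$ maximal ideals. Every solution of the system $\sum p_\nu f(x+b\nu)=p(y)f(x)$ is a sum $\sum_wf_w$. Here $f_w$ is a finite linear combination of translates of $f$, and

$$f_w(x+b\nu)=e^{-2\pi ib\nu\cdot wy}f_w(x).$$

*Proof.* The $m_{\varpi_i}$ generate the invariants, and the quotient of a torus by $W$ is unramified along a free orbit. The second assertion follows from the Chinese remainder theorem. ∎

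**Lemma 2.** There is a finite set $B\subset L$, containing 0, such that all solutions of $D_pf=p(y)f$ satisfy relations

$$f(x+b\nu)=\sum_{\beta\in B}r_{\nu\beta}(x,y)f(x+b\beta)\qquad(\nu\in L).$$

Each $r_{\nu\beta}$ is a fixed polynomial in the $m_{\varpi_i}(y)$, in translates of the coefficients of the $D_{m_{\varpi_i}}$, and in translates of the reciprocals of their extreme coefficients.

*Proof.* Let $B$ be the union of the orbits of the vectors $\sum_{i\in I}\varpi_i$, $I\subset\{1,\dots,n\}$. If $\nu=w\nu^+\notin B$ with $\nu^+$ dominant, then $\nu^+-2\varpi_i$ is dominant for some $i$. Put $\nu'=\nu-w\varpi_i$.

For $\kappa\in\operatorname{conv}(W\varpi_i)$ with $\kappa\ne w\varpi_i$, we have $|\kappa|\le|\varpi_i|$ and $\nu'\cdot\kappa<\nu'\cdot w\varpi_i$. Thus $|\nu'+\kappa|<|\nu|$. Solve the equation for $m_{\varpi_i}$ at $x+b\nu'$ for $f(x+b\nu)$, and induct on $|\nu|$. ∎

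## 4. Construction for non-real $b$

In §§4–6, $b\notin\mathbb R$ and $\delta=\min(|\operatorname{Im}b|,\frac12)$. Except in §5, constants are independent of $\delta$.

### 4.1 Good points

Let $d(y)$ be the minimum of $\delta$ and the distances to $\Lambda$ from the numbers

$$(w\lambda_0-w'\lambda_0)\cdot y\ \ (w\ne w'),\qquad\hat\alpha\cdot y,\qquad\hat\alpha'\cdot y+\hat\gamma\ \ (\hat\gamma\in\hat G_{\hat\alpha}).$$

It is invariant under $W$ and under translations by $b\hat L+b^{-1}\hat L$.

Fix a unit vector $v_0\in V$ on which none of these linear forms vanishes. Distinct points of $\Lambda$ are at least $\theta\delta$ apart, so a disc of bounded radius contains $O(\delta^{-2})$ of them. By the pigeonhole principle, every $y$ is the centre of a circle $\{y+\zeta v_0:|\zeta|=r\}$, with $r\le\epsilon$, on which $d\ge\theta\epsilon\delta^2$.

We call points satisfying this inequality *good*. Good points $x$ are defined dually. By the maximum principle on these circles, it suffices to estimate a holomorphic function at good points.

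### 4.2 The series

Write

$$A^p_\nu=e^{-2\pi ib\rho\cdot\nu}\sum_{\beta\in L^*_+}a^p_{\nu\beta}X^{-\beta},\qquad H_b(x,y)=\sum_{\mu\in L^*_+}K_\mu(y)X^{-\mu},\quad K_0=1.$$

In this subsection and in §5, $|\mu|=\lambda_0\cdot\mu$ denotes the height. The series $e^{2\pi i(\rho-y)\cdot x}H_b$ solves $D_pf=p(y)f$ if and only if

$$\bigl(p(y)-p(y-b\mu)\bigr)K_\mu=\sum_{\beta\ne0}\sum_\nu a^p_{\nu\beta}\,Y^\nu q^{-\nu\cdot(\mu-\beta)}K_{\mu-\beta}.\tag{4.1}$$

Define $K_\mu$ by (4.1) with $p=m_{\lambda_0}$. By (M1), it is a rational function of the $Y^\nu$ with $\nu\in\hat L^*$.

**Lemma 3.**

(a) The formal series $\hat c(y)e^{2\pi i(\rho-y)\cdot x}H_b(x,y)$ satisfies both systems with step $b$ in part 3 of the theorem.

(b) The poles of $K_\mu$ lie on $\hat\alpha\cdot y\in mb+\mathbb Zb^{-1}$, with $\alpha>0$ and $1\le m\le|\mu|$.

(c) $|K_\mu(y)|\le d(y)^{-N|\mu|}$.

*Proof.* (a) Each coefficient of these equations is an identity of rational functions of $Y$. Since $|q|\ne1$, the points $y=\rho+b\lambda$ with $\lambda$ far inside the chamber are Zariski dense. At such a point, $X^\lambda H_b$ agrees with $P_\lambda$ as far as the defining recursion has nonzero denominators. So (M4) gives the identities for generic couplings. Continuity gives them for all couplings.

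(b) Invariants separate orbits. Hence (4.1) creates a new singularity only where

$$(1-w)y\in b\mu+b^{-1}L^*\quad\text{for some }w\in W.\tag{4.2}$$

This set has codimension one only when $w=s_\alpha$ is a reflection. Then $(\hat\alpha\cdot y)\alpha'\in b\mu+b^{-1}L^*$. Since $b$ and $b^{-1}$ are independent over $\mathbb R$, and $\alpha'$ is primitive in $L^*$, we get $\mu=m\alpha'$ and $\hat\alpha\cdot y\in mb+\mathbb Zb^{-1}$.

(c) Let $p_k\in\mathbb C[L]^W$ be the $k$-th elementary symmetric function of the $|W|$ monomials with exponents $w\lambda_0$. Freeze $y$ and use (4.1) with

$$p=\sum_k(-Y^{\lambda_0})^{|W|-k}p_k.$$

Let $Y'$ correspond to $y-b\mu$. Then $p(y)=0$ and $p(y-b\mu)=\prod_w(Y'^{\,w\lambda_0}-Y^{\lambda_0})$. Put

$$M_0=\prod_w\max\bigl(|Y'^{\,w\lambda_0}|,|Y^{\lambda_0}|\bigr).$$

For $\mu\ne0$, each number $(w\lambda_0-\lambda_0)\cdot y-b\,w\lambda_0\cdot\mu$ has distance at least $\theta d(y)$ from $\mathbb Zb^{-1}$. This includes $w=1$. Therefore $|p(y-b\mu)|\ge\theta d(y)^{|W|}M_0$.

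A shift $\nu$ in $D_{p_k}$ lies in the convex hull of the sums of $k$ distinct vectors $w\lambda_0$. So $|Y^{\lambda_0}|^{|W|-k}|Y'^{\,\nu}|\le M_0$. Also $|a^{p_k}_{\nu\beta}|\le C^{|\beta|}$ for $\beta\neq0$, by (M2). Thus

$$|K_\mu|\le Cd(y)^{-|W|}\sum_{\beta\ne0}C^{|\beta|}|K_{\mu-\beta}|,$$

and (c) follows by induction. ∎

Put $z(x)=\max_{i,\pm}|\exp(2\pi ib^{\pm1}\alpha_i'\cdot x)|$. Let $\mathcal X$ be the convex set $\{z(x)<\delta^N\}$, with $N$ large.

For $y$ in a bounded set, (4.2) holds for only finitely many $\mu$. So one finite product of the linear factors in (b) clears the poles of all $K_\mu$ there. By (c) on good circles, $H_b$ converges to a meromorphic function on $\mathcal X\times V_{\mathbb C}$, locally uniformly in the parameters. Define

$$\psi(x,y)=\hat c(y)e^{2\pi i(\rho-y)\cdot x}H_b(x,y)H_{1/b}(x,y),\qquad\Phi(x,y)=\sum_{w\in W}\psi(x,wy).\tag{4.3}$$

The factor $H_{1/b}$ is $bL$-periodic in $x$ and $b\hat L$-periodic in $y$, and likewise with $b$ and $1/b$ exchanged. Hence $\psi$ and $\Phi$ satisfy all four systems.

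The function $\Phi$ is symmetric in $b\leftrightarrow1/b$. The symmetries of $P_\lambda$ in (M4) pass to $K_\mu$ by Zariski density and give

$$\Phi(-w_0x,-w_0y)=\Phi(x,y),\qquad\overline{\Phi(x,y;b,\mathbf g)}=\Phi(-\bar x,\bar y;\bar b,\bar{\mathbf g}).\tag{4.4}$$

### 4.3 Cancellation of poles

**Proposition 4.** $\hat{\mathcal E}(y)\Phi(x,y)$ is holomorphic on $\mathcal X\times V_{\mathbb C}$, jointly with the parameters.

*Proof.* The possible poles lie on $\hat\alpha\cdot y\in\Lambda$. They are independent of $x$ and $\mathbf g$, so we may take $\mathbf g$ generic and $z(x)$ as small as needed.

Fix $\alpha>0$ and restrict to a generic line $y=y^\perp+u\alpha'/2$, where $u=\hat\alpha\cdot y$. We claim that $\psi$ has at most a simple pole at $u=mb+k/b$, and that its residue $r_{m,k}$ is even in $m$ and in $k$. Then $\psi(x,y)+\psi(x,s_\alpha y)$ is regular at these points. Pairing the terms of (4.3) then proves the proposition.

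For $m,k\le0$, both $H$ factors are regular and $\hat c$ has a simple pole.

Now fix $k$, and suppose the poles are at most simple at all $(m',k)$ with $m'\le0$. Let $m>0$. Choose $\nu\in\hat L$ with $\hat\alpha\cdot\nu\ge m$, and let $\hat p$ be its orbit sum. Write the dual equation at $y'=y-b\nu$ and apply an arbitrary $D_p$ in $x$:

$$\sum_\kappa\hat A^{\hat p}_\kappa(y')\,p(y'+b\kappa)\,\psi(x,y'+b\kappa)=D_p(\hat p\psi)(x,y').$$

The right side has at most a simple pole at $u=mb+k/b$.

At that value of $u$, exactly one other point $y'+b\kappa$ is equivalent to $y$ under $W\ltimes b^{-1}L^*$. It is given by $\kappa=\nu':=\nu-m\alpha'$. Choose $p$ so that $p-1$ vanishes to high order at this orbit, and $p$ vanishes to high order at the other orbits that occur. It follows that

$$\hat A^{\hat p}_\nu(y')\psi(x,y)+\hat A^{\hat p}_{\nu'}(y')\psi(x,y-mb\alpha')$$

has at most a simple pole.

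Since $\hat D_{\hat p}p$ is a Laurent polynomial, $\hat A^{\hat p}_\nu+\hat A^{\hat p}_{\nu'}$ is regular there. By (3.1), $\hat A^{\hat p}_\nu$ has exactly a simple pole. By hypothesis, $\psi(x,y-mb\alpha')$ has at most a simple pole. Hence $\psi(x,y)-\psi(x,y-mb\alpha')$ is regular. So the pole at $(m,k)$ is at most simple and $r_{m,k}=r_{-m,k}$.

Apply this for all $k\le0$, and then exchange $b$ and $1/b$. This proves the claim. ∎

## 5. Duality

**Proposition 5.** $\Phi(x,y)=\hat\Phi(y,x)$ on $\mathcal X\times\hat{\mathcal X}$.

*Proof.* Fix the parameters, a vector $v\in V_+$, and a generic $x\in iV$ with $z(x)$ small. Put

$$\Theta(y)=e^{-2\pi i\hat\rho\cdot y}\bigl(\Phi(x,y)-\hat\Phi(y,x)\bigr),\qquad M_r(t)=\sup_{|y-itv|\le r}|\Theta(y)|.$$

For each $r$, the function $\Theta$ is holomorphic on these balls when $t$ is large.

*Step 1: $M_r(t)$ decays exponentially.* Put $\|Y\|=\max_i|Y^{-\hat\alpha_i'}|$. By Lemma 3(b), $K_\mu(wy)$ has no poles where $\|Y\|\le C^{-|\mu|}$. By Lemma 3(c) and good circles, it is bounded there by $C^{|\mu|}$, after enlarging $C$. It is therefore holomorphic on this polydisc in the variables $Y^{-\hat\alpha_i'}$. Let $K^w_\mu$ be its value at the centre.

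Schwarz's lemma inside the polydisc, and Lemma 3(c) outside it, give

$$|K_\mu(wy)-K^w_\mu|\le C^{|\mu|}\|Y\|$$

at good points. So at good points $H_b(x,wy)=H^w_b(x)+O(\|Y\|)$, where $H^w_b=\sum K^w_\mu X^{-\mu}$.

For dominant $\lambda$, divide the equation for $m_\lambda$ by $Y^\lambda$ and let $t\to\infty$. Only the shift $w\lambda$ survives. Thus $f=e^{2\pi i\rho\cdot x}H^w_b$ satisfies

$$A^{m_\lambda}_{w\lambda}(x)f(x+bw\lambda)=f(x).$$

By (3.1), so does $c(w^{-1}x)$. By §2.1,

$$c(w^{-1}x)=\chi(w^{-1})e^{2\pi i\rho\cdot x}h_b(x)h_{1/b}(x),$$

where $h_b$ is a power series in the $X^{-\alpha_i'}$ with constant term 1, and $h_{1/b}$ is its modular partner. The power series $H^w_b/h_b$ is invariant under translations by $bL$, so it equals 1. Similarly $H^w_{1/b}=h_{1/b}$.

Now (3.2) and (3.3) give, at good points of our balls,

$$e^{-2\pi i\hat\rho\cdot y}\Phi(x,y)=\sum_wc(wx)e^{-2\pi i\,wx\cdot y}+O(e^{-\theta t}).$$

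The function $e^{-2\pi i\hat\rho\cdot y}\hat\Phi(y,x)$ has the same expansion by definition. The maximum principle completes Step 1.

*Step 2: $\Theta=0$.* The lattice $b\hat L+b^{-1}\hat L$ is cocompact in $V_{\mathbb C}$. Apply the dual of Lemma 2 for both periods. Its coefficients are bounded on our balls for large $t$. So we can fix $r$ such that, for every $r'$,

$$M_{r'}(t)\le C(r')M_r(t)\quad\text{for large }t.$$

Suppose $\Theta\ne0$. By Step 1 there is $\theta>0$ with the following property: for every $T>0$, some sequence $t_j\to\infty$ satisfies $M_r(t_j+T)\le e^{-\theta T}M_r(t_j)$. By Montel's theorem, a subsequence of $\Theta(it_jv+\cdot)/M_r(t_j)$ converges to an entire function $f$ with

$$\sup_{|y|\le r}|f|=1,\qquad\sup_{|y-iTv|\le r}|f|\le e^{-\theta T}.\tag{5.1}$$

By (M2), $f$ solves the constant-coefficient systems for both periods. Lemma 1 splits it into pieces $f_{w,w'}$, with multipliers given by $wx$ for step $b$ and by $w'x$ for step $1/b$.

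Expand $e^{2\pi i\,wx\cdot y}f_{w,w'}$ in the Fourier modes $e^{2\pi i\nu\cdot y/b}$, $\nu\in\hat L^*$. A mode can occur only if $w'x-wx+\nu/b\in b\hat L^*$. For generic $x$ this forces $w=w'$ and $\nu=0$.

So $f$ lies in the span of the functions $e^{-2\pi i\,wx\cdot y}$. Translation by $iTv$ acts on this finite-dimensional space by diagonal matrices with unimodular entries. This contradicts (5.1) for large $T$.

Thus $\Theta=0$. The identity theorem extends the equality to $\mathcal X\times\hat{\mathcal X}$. ∎

By Propositions 4 and 5, $\mathcal E\hat{\mathcal E}\Phi$ is holomorphic on $(\mathcal X\times V_{\mathbb C})\cup(V_{\mathbb C}\times\hat{\mathcal X})$. Take its Taylor series at a point of $\mathcal X\times\hat{\mathcal X}$. By logarithmic convexity of the domain of convergence, it converges everywhere, locally uniformly in the parameters. Duality gives $W$-invariance in $x$. With (4.4), this proves parts 1–3 of the theorem for non-real $b$.

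## 6. An estimate as $b$ approaches the real axis

For a large integer $M$, put

$$\Pi(x)=\prod_{\alpha\in R}\ \prod_{|m|,|k|\le M}(\alpha\cdot x+mb+k/b)\prod_{\gamma\in G_\alpha}(\alpha'\cdot x+\gamma+mb+k/b).$$

Given a tube and a compact parameter set, we choose $M$ so that $\Pi$ clears the poles of each of $1/\mathcal E$, $c(wx)$ and $\Delta$ in a larger tube. We can also make it clear the poles of any finite list of coefficients $A^p_\nu$. Put

$$\mathcal N(x,y)=\max_w|e^{2\pi i(\rho-wy)\cdot x}|.$$

**Proposition 6.** For $x,y$ in a tube and $\operatorname{Im}x\in\overline{V_+}$,

$$|\Pi(x)\hat\Pi(y)(\Phi-\Phi^{\rm as})(x,y)|\le e^{C\delta^{-2}(1+|y|)}\,e^{\epsilon|x|-\theta\ell(x)}\,\mathcal N(x,y).\tag{6.1}$$

*Proof.* The function on the left is holomorphic. Moving $x$ and $y$ by at most $\epsilon$ changes $\mathcal N$ by a factor at most $e^{C(1+|y|)+2\pi\epsilon|x|}$. So, after shrinking $\epsilon$, it suffices to treat good $x,y$ within distance 1 of the region. The polynomial factors are absorbed by the right side.

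At good $y$, (2.2) and Lemma 3(c) give

$$|\Phi^{\rm as}|\le\delta^{-C}e^{C|y|}\mathcal N,\qquad|\Phi-\Phi^{\rm as}|\le z(x)\,\delta^{-C}e^{C|y|}\mathcal N.\tag{6.2}$$

The first bound holds for every $x\in V_{\mathbb C}$, and the second whenever $z(x)\le\delta^N$. In our region $z(x)\le Ce^{-\theta\ell(x)}$, so this settles the case $z(x)\le\delta^N$.

Otherwise $e^{\theta\ell(x)}\le C\delta^{-N}$, and it remains to bound $\Phi$. Consider the vector

$$\mathbf v(x)=\bigl(\Phi(x+b\beta+\beta'/b,\,y)\bigr)_{\beta,\beta'\in B}.$$

Let $s=\pm(b-b^{-1})\lambda_0$, with the sign of $\operatorname{Im}b$. Translation by $s$ preserves good points, and $z(x+s)\le e^{-\theta\delta}z(x)$.

At good points, the coefficients $A_\nu^p$ are bounded by $\delta^{-C}$, by (M2) and $W$-invariance. So are the reciprocals of the extreme coefficients, by (3.1). Lemma 2 for both periods gives

$$|\mathbf v(x)|\le\delta^{-C}e^{C|y|}\,|\mathbf v(x+s)|.$$

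After $k\le C\delta^{-1}\log(1/\delta)$ steps, (6.2) applies to every entry. Meanwhile $\mathcal N$ has changed by a factor at most $e^{Ck(1+|y|)}$. The total loss is at most

$$\exp\bigl(C\delta^{-1}\log^2(1/\delta)(1+|y|)\bigr),$$

which proves (6.1). ∎

The polynomials $\Pi,\hat\Pi$ have a fixed number of linear factors. Every point is therefore the centre of a small circle on which they are bounded below. By the maximum principle, we may drop them from estimates of functions that are holomorphic near the point. In particular, on compact sets,

$$|\mathcal E\hat{\mathcal E}\Phi|\le e^{C\delta^{-2}}.\tag{6.3}$$

## 7. Continuation to real $b$

We use the Levinson–Sjöberg theorem, with Domar's proof [D].

**Lemma 7.** Let $U$ be a disc, $K\subset U$ compact, and $N>0$. The subharmonic functions $u$ on $U$ with $u(b)\le|\operatorname{Im}b|^{-N}$ are uniformly bounded above on $K$.

*Proof.* Suppose $u(b)\ge2^k$. The set $\{u\ge2^{k-1}\}$ fills less than a quarter of the disc of radius $r_k=10\cdot2^{-(k-1)/N}$ about $b$. By the sub-mean-value inequality, that disc contains a point where $u\ge2^{k+1}$. If $b\in K$ and $\sum_{j\ge k}r_j<\operatorname{dist}(K,\partial U)$, iteration makes $u$ unbounded above on a compact subset of $U$. This is impossible. ∎

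**Proposition 8.** $\mathcal E\hat{\mathcal E}\Phi$ extends holomorphically across $b\in(0,\infty)$.

*Proof.* By modular symmetry, it suffices to work in a small disc $U$ about $b_0\in(0,1]$.

*Step 1: the obstruction.* Let $\mathcal A$ be the Banach space of holomorphic functions on $U\setminus\mathbb R$ with norm

$$\|f\|=\sup|f(b)|\exp(-|\operatorname{Im}b|^{-3}).$$

Let $\mathcal A_0$ consist of those that extend holomorphically to $U$. By Lemma 7, $\mathcal A_0$ is closed, and norm convergence in $\mathcal A_0$ implies locally uniform convergence on $U$. The algebra $H^\infty(U)$ acts on $\mathcal A/\mathcal A_0$.

Define couplings $\mathbf g^0(b)$ by $g_\alpha=0$ in the reduced case. For $BC_n$, take

$$g=0,\qquad(\gamma_0,\dots,\gamma_3)=\Bigl(0,\ \frac b2,\ \frac1{2b},\ \frac b2-\frac1{2b}\Bigr).$$

These are free couplings for the operators with step $b$. At these couplings, $\varrho:=b\rho$ equals $0$ in the reduced case and $-\frac12(1,\dots,1)$ for $BC_n$.

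Substitute $x=b\xi$, $y=\eta/b$ and $\mathbf g=\mathbf g^0(b)+\sigma$. By (6.3), $\mathcal E\hat{\mathcal E}\Phi$ is an entire $\mathcal A$-valued function of $(\xi,\eta,\sigma)$. We must show that its class in $\mathcal A/\mathcal A_0$ vanishes. By the identity theorem, it suffices to do this for small $\sigma$, for $\xi$ in an open set, and for generic $\eta$ in a small ball of $iV_+$.

Fix such an $\eta$. If $U$ and $\sigma$ are small, then $\hat{\mathcal E}$ and $\hat\Pi$ have no zeros near $y=\eta/b$, and all $\hat c(wy)$ are holomorphic there.

The zeros of $\mathcal E(b\xi)$ lie on $\alpha'\cdot\xi=(Q-\gamma)/b+m+kb^{-2}$, with $m,k\ge0$. At $\sigma=0$, the possible values of $(Q-\gamma)/b$ are

$$1+b^{-2},\qquad\tfrac12+b^{-2},\qquad1+\tfrac12b^{-2},\qquad\tfrac12+\tfrac32b^{-2}.$$

All are at least $\frac32$ at $b_0$. So for small $U$ and $\sigma$, there are no zeros in the star-shaped, $W$-stable domain

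$$\Omega=\{\xi:\ |\operatorname{Re}\alpha'\cdot\xi|<\tfrac54+|\operatorname{Im}\alpha'\cdot\xi|\ \text{ for all }\alpha\}.$$

Let $F(\xi,\sigma)\in\mathcal A/\mathcal A_0$ be the class of $\Phi$, for $\xi\in\Omega$. Suppose $F\not\equiv0$. Take a Taylor coefficient in $\sigma$ that is not identically zero and has minimal total degree. Compose it with a suitable continuous linear functional. This gives a nonzero, $W$-invariant holomorphic function $J:\Omega\to\mathbb C$. Put $J^\circ=e^{-2\pi i\varrho\cdot\xi}J$.

*Step 2: $J^\circ$ solves the free equations.* Let $\operatorname{Re}\xi$ be bounded and $\ell(\xi)$ large. Then $A^p_\nu(b\xi)$ is holomorphic in $\sigma$ with values in $H^\infty(U)$. At $\sigma=0$ it equals $p_\nu e^{-2\pi i\varrho\cdot\nu}$. The eigenvalue $p(\eta/b)$ is independent of $b$. By minimality of the degree,

$$\sum_\nu p_\nu J^\circ(\xi+\nu)=\Bigl(\sum_\nu p_\nu e^{-2\pi i\nu\cdot\eta}\Bigr)J^\circ(\xi).$$

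Fix a large $r$, and then $r'\gg r$. By Lemma 1, for $|\operatorname{Re}\xi|<r$ and $\ell(\xi)>r'$,

$$J^\circ=\sum_wJ_w,\qquad J_w(\xi)=\sum_{\mu\in L^*}a_{w,\mu}e^{2\pi i(\mu-w\eta)\cdot\xi}.\tag{7.1}$$

Each $J_w$ is a finite linear combination of translates of $J^\circ$.

*Step 3: only $\mu\in L^*_+\setminus\{0\}$ occur.* Let $\xi=\xi_0+itv$, with $\xi_0$ in a bounded subset of $V$ and $v\in V_+$. Consider

$$G_t=e^{-2\pi i\varrho\cdot\xi}(\Phi-\Phi^{\rm as})(b\xi,\eta/b)\in\mathcal A.$$

We have $z(b\xi)\le Ce^{-\theta t}$, with $\theta$ depending on $v$. For $\delta\ge1/t$, apply (6.2) on a good circle about $\eta/b$. This gives

$$|G_t|\le Ct^Ce^{-\theta t+C_0(\epsilon+|\sigma|)t},$$

where $C_0$ is independent of $\epsilon$. This tends to zero for small $\epsilon$ and $\sigma$.

For $\delta\le1/t$, the point $b\xi$ lies in a fixed tube. Then (6.1) gives $|G_t|\le e^{C\delta^{-2}}$, and $\sup_{\delta\le1/t}e^{C\delta^{-2}-\delta^{-3}}\to0$.

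Hence $\|G_t\|\to0$, uniformly in $\xi_0$ and in small $\sigma$. Since $\Phi^{\rm as}\in\mathcal A_0$, Cauchy's estimates in $\sigma$ show that $J^\circ\to0$. So each $J_w\to0$. Therefore $a_{w,\mu}=0$ unless $\mu\cdot v>0$ for all $v\in V_+$, as claimed.

*Step 4: the expansion (7.1) continues across the walls.* Fix $i$ and put $u=\alpha_i'\cdot\xi$. The convex domain

$$\Omega_i=\{\xi:\ \alpha'\cdot\operatorname{Im}\xi>r'\text{ for all }\alpha>0,\ \alpha\ne\alpha_i\}$$

is stable under $s_i$.

As $\eta$ is generic, the multipliers of $J_w$ and $J_{w'}$ agree on $L\cap\alpha_i^\perp$ only for $w'\in\{w,s_iw\}$. So $j=J_w+J_{s_iw}$ is a linear combination of translates of $J^\circ$ by vectors in $L\cap\alpha_i^\perp$. These translations do not change $u$. Thus $j$ is holomorphic on the part of $\Omega_i$ where $|\operatorname{Re}\xi|<r/2$ and $|\operatorname{Re}u|<\frac54$.

The multipliers of $J_w$ and $J_{s_iw}$ differ on $\varpi_i$. So $J_w$ is a linear combination of $j(\xi)$ and $j(\xi+\varpi_i)$. It therefore continues to the part of $\Omega_i$ where

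$$|\operatorname{Re}\xi|<r/4,\qquad-\tfrac54<\operatorname{Re}u<\tfrac14.$$

This strip has width greater than 1, so its $L$-translates cover $\Omega_i$. Their nonempty overlaps are convex and meet the region $\ell(\xi)>r'$. By quasi-periodicity, $J_w$ extends holomorphically to $\Omega_i$, and its Fourier series converges there.

The identity (7.1) thus holds near all of $iV\cap\Omega_i$. Now $J\circ s_i=J$, and expansions of the form (7.1) are unique. Since $\eta$ is imaginary, taking real parts of the frequencies shows that

$$\Sigma=\{\varrho+\mu:\ a_{w,\mu}\ne0\text{ for some }w\}$$

is stable under every $s_i$, hence under $W$.

*Step 5: contradiction.* The set $\Sigma$ is nonempty because $J\ne0$. By Step 3, it lies in $\varrho+(L^*_+\setminus\{0\})$.

In the reduced case $\varrho=0$. This is impossible, because every $W$-orbit sums to zero.

For $BC_n$, the set $\Sigma\subset(\mathbb Z+\frac12)^n$ contains a vector whose coordinates are all at most $-\frac12$. The corresponding $\mu$ has nonpositive coordinates. But the first nonzero coordinate of an element of $L^*_+\setminus\{0\}$ is positive.

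So $F\equiv0$. ∎

Parts 1–3 of the theorem and (4.4) now hold for all $\operatorname{Re}b>0$.

For fixed $x,y,\mathbf g$, consider

$$\frac1{1+|y|}\log\frac{|\Pi\hat\Pi(\Phi-\Phi^{\rm as})|}{e^{\epsilon|x|-\theta\ell(x)}\mathcal N}.$$

This is subharmonic in $b$, because $\log\mathcal N$ is harmonic in $b$. By Lemma 7, **the estimate (6.1) holds for all $\operatorname{Re}b>0$ with $\delta^{-2}$ replaced by 1.** This proves part 4.

## 8. Inversion and unitarity

Let $\mathcal P$ be the connected open set of parameters for which all couplings and dual couplings have real part in $(0,\operatorname{Re}Q)$. For these parameters, $\Phi$, $\Delta$ and $\hat\Delta$ have no poles on $iV$.

We use the dual form of the improved estimate (6.1). In tubes, away from the poles, and for $\operatorname{Im}y\in\overline{V_+}$,

$$|\Phi(x,y)|\le Ce^{C|x|+\epsilon|y|}\max_w|e^{2\pi i(\hat\rho-wx)\cdot y}|,\qquad|\hat\Delta(y)|\le C|e^{-4\pi i\hat\rho\cdot y}|.\tag{8.1}$$

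The second bound comes from (2.2). For $x,y\in iV$ with $\ell(y)$ large,

$$|\Pi(x)|\,\Bigl|e^{-2\pi i\hat\rho\cdot y}\Phi(x,y)-\sum_wc(wx)e^{-2\pi i\,wx\cdot y}\Bigr|\le Ce^{C|x|+\epsilon|y|-\theta\ell(y)}.\tag{8.2}$$

### 8.1 Decay of the transform

Let $f,\phi$ be $W$-invariant. Suppose each function $f\,\Delta A^{p^*}_{-\nu}\,\phi(\cdot-b\nu)$ is holomorphic and decays exponentially between $iV$ and $iV+b\nu$. Then (M3) and Cauchy's theorem give

$$\int_{iV}(D_pf)\,\phi\,\Delta\,dx=\int_{iV}f\,(D_{p^*}\phi)\,\Delta\,dx.\tag{8.3}$$

Taking $\phi=\Phi(\cdot,-y)$, we obtain

$$p(y)\,\mathcal Ff(y)=\mathcal F(D_pf)(y).\tag{8.4}$$

As in [BK], this yields decay. Apply it to the polynomials $p_k$ from the proof of Lemma 3. Cauchy's bound for the roots of a polynomial gives $\max_k|p_k(y)|\ge\frac12\max_w|Y^{w\lambda_0}|$, which grows exponentially with $|y|$. If $\Delta D_{p_k}f$ decays faster than every exponential, then (8.1) gives

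$$|\mathcal Ff(y)|\le Ce^{-\theta|y|}\,|e^{2\pi i\hat\rho\cdot y}|\qquad(\operatorname{Im}y\in\overline{V_+}).\tag{8.5}$$

In that case $\mathcal G\mathcal Ff$ converges absolutely on $iV$.

Let $\mathcal O$ be the space of $W$-invariant entire functions that decay faster than every exponential in every tube.

**Proposition 9.** For parameters in $\mathcal P$, and $M$ large enough, $\mathcal G\mathcal Ff=f$ on $iV$ for all $f\in\Pi^3\mathcal O$.

### 8.2 Proof of Proposition 9

*Step 1: reduction to small real $b$.* Let $f=\Pi^3f_0$, with $f_0\in\mathcal O$ independent of the parameters. The three factors $\Pi$ clear the poles of $\Delta$, $A^{p^*}_{-\nu}$ and $\Phi(\cdot-b\nu,-y)$. So, for $M$ large, (8.5) holds on $iV_+$ uniformly on any given relatively compact connected open subset of $\mathcal P$. Thus $\mathcal G\mathcal Ff(x)-f(x)$ is holomorphic in the parameters there.

It therefore suffices to prove $\mathcal G\mathcal Ff=f$ for all $f\in\mathcal O$ when $b>0$ is small and all couplings are real and within distance 1 of $Q/2$.

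In this regime, $\Phi$, $\Delta$ and $\hat\Delta$ have no poles in the tube of radius 2. For the finitely many $p$ used below, the poles of $A^p_\nu$ in that tube are simple and lie on $\alpha\cdot x\in b\mathbb Z$. They are cancelled by the factors $\sin(\pi\alpha\cdot x/b)$ of $\Delta$. The same holds for the dual operators.

Let $\mathcal S$ be the space of holomorphic functions on $|\operatorname{Re}x|<1$ that decay there faster than every exponential. For every invariant $f\in\mathcal S$, (8.4) and (8.5) now hold on $|\operatorname{Re}y|\le1$.

*Step 2: $\mathcal K=\mathcal G\mathcal F$ is a multiplication operator.* We adapt the classical division proof of Fourier inversion. Let $\hat p$ be one of the generators $m_{\hat\varpi_j}$. The dual equations give $\mathcal F(\hat pf)=\hat D_{\hat p^*}\mathcal Ff$. By (8.1) and (8.5), the dual of (8.3) applies to $\mathcal Ff$ and $\Phi(x,\cdot)$. Hence

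$$\mathcal K(\hat pf)=\hat p\,\mathcal Kf\qquad(f\in\mathcal S^W).\tag{8.6}$$

Fix $x_0\in iV_+$, and let $f\in\mathcal O$ vanish at $x_0$, hence on $Wx_0$. For $w\in W$, use the coordinates $\zeta_j=\hat\varpi_j\cdot(x-wx_0)$. We can write $f=\sum\zeta_jf_j$ with $f_j\in\mathcal S$. To do so, subtract $e^{\zeta_1^2}f|_{\zeta_1=0}$, divide by $\zeta_1$, and repeat with the remaining coordinates.

Since $b$ is small, $\zeta_j/(e^{-2\pi ib\zeta_j}-1)$ is holomorphic and of at most linear growth in the tube. So $f\in\mathfrak m_w\mathcal S$, where $\mathfrak m_w\subset\mathbb C[\hat L]$ is the maximal ideal of $wx_0$.

These ideals are pairwise comaximal, so $f\in(\bigcap_w\mathfrak m_w)\mathcal S$. By Lemma 1 and averaging over $W$,

$$f=\sum_j\bigl(m_{\hat\varpi_j}-m_{\hat\varpi_j}(x_0)\bigr)h_j,\qquad h_j\in\mathcal S^W.$$

By (8.6), $\mathcal Kf(x_0)=0$. Hence there is a number $a$ such that $\mathcal Kf(x_0)=af(x_0)$ for all $f\in\mathcal O$.

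*Step 3: $a=1$.* We test at high frequency. Fix $v\in V_+$, and put

$$y_t=itv,\qquad h=\Pi\,e^{\pi x\cdot x},\qquad f_t(x)=h(x)\sum_we^{-2\pi i\,wx\cdot y_t}.$$

For $y\in iV_+$ let

$$I_t(y)=e^{-2\pi i\hat\rho\cdot y}\mathcal Ff_t(y)=\int_{iV}h(x)e^{-2\pi ix\cdot y_t}\,e^{-2\pi i\hat\rho\cdot y}\Phi(-x,y)\,\Delta(x)\,dx.$$

Shifting the contour by $-b\varpi_i$ and using (8.1) gives

$$|I_t(y)|\le Ce^{\epsilon|y|}e^{2\pi b\,\varpi_i\cdot\operatorname{Im}(y-y_t)}.$$

Next use (8.4) with $p=m_{\varpi_i}$. We have $p(y)\ge e^{2\pi b\varpi_i\cdot\operatorname{Im}y}$, while $|\Delta D_pf_t|$ is at most $e^{2\pi b\varpi_i\cdot\operatorname{Im}y_t}$ times a fixed Gaussian. This gives the same bound with the opposite sign in the last exponent. Together,

$$|I_t(y)|\le Ce^{\epsilon|y|-\theta|y-y_t|}.$$

Choose $\kappa>0$ so that the closed ball of radius $\kappa$ about $v$ lies in $V_+$. For small $\epsilon$, the region $|y-y_t|>\kappa t$ contributes $o(1)$ to $\mathcal Kf_t(x_0)$.

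On $|y-y_t|\le\kappa t$, use (8.2) for both kernels and (3.2) for $\hat\Delta$. The errors are exponentially small in $t$. Since $c(-wx)\Delta(x)=1/c(wx)$, we get

$$\mathcal Kf_t(x_0)=\sum_{w,w'}c(w'x_0)\int_{|y-y_t|\le\kappa t}e^{-2\pi i\,w'x_0\cdot y}\int_{iV}\frac{h(x)}{c(wx)}e^{2\pi ix\cdot(w^{-1}y-y_t)}\,dx\,dy+o(1).$$

Each $h(x)/c(wx)$ is a Schwartz function on $iV$. For $w\ne1$ we have $|w^{-1}y-y_t|\ge\theta t$, so these terms tend to zero. For $w=1$, ordinary Fourier inversion gives

$$\mathcal Kf_t(x_0)=\sum_{w'}h(x_0)e^{-2\pi i\,w'x_0\cdot y_t}+o(1)=f_t(x_0)+o(1).$$

The parameters are real and $x_0$ is regular, so $h(x_0)\ne0$. Thus $f_t(x_0)$ is a nonzero trigonometric sum in $t$, and it does not tend to zero. Hence $a=1$. By invariance and continuity, $\mathcal Kf=f$ on $iV$. ∎

### 8.3 Proof of part 5

Under the hypotheses of part 5, $\bar b\in\{b,b^{-1}\}$ and $\mathbf g$ is real. On $iV$ we then have $\Delta=|c|^{-2}$ and $\hat\Delta=|\hat c|^{-2}$. By (4.4), $\overline{\Phi(x,y)}=\Phi(-x,y)$ there.

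For $f\in\Pi^3\mathcal O$, Fubini's theorem and Proposition 9 give

$$\|\mathcal Ff\|^2=\langle\mathcal G\mathcal Ff,f\rangle=\|f\|^2.$$

The space $\Pi^3\mathcal O$ is dense. Indeed, suppose $k$ is orthogonal to it, and extend $k$ invariantly to $iV$. Then $\bar k\,\Pi^3e^{\pi x\cdot x}\Delta$ has vanishing moments and an entire Fourier transform. So $k=0$.

Thus $\mathcal F$ extends to an isometry. By duality, $\mathcal G\phi=\overline{\hat{\mathcal F}\bar\phi}$, so $\mathcal G$ also extends to an isometry. Fubini's theorem on the two dense test spaces gives $\mathcal G=\mathcal F^*$. Therefore $\mathcal F$ is unitary with inverse $\mathcal G$.

Pairing with test functions shows that both extensions are given by their defining integrals on compactly supported functions. This completes the proof of the theorem. ∎
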